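\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
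\newcommand{\fv}{\mathfrak{v}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\hn}{\widehat{\mathfrak{n}}}
\newcommand{\hrho}{\widehat{\rho}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\catO}{\mathsf{O}}
\newcommand{\Cas}{\mathsf{C}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}
\title[Exceptional minuscule varieties as direct summands]{The Cayley plane, the Freudenthal variety, and direct summands of polynomial rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is an open problem to determine which homogeneous coordinate rings are direct summands of polynomial rings. For Grassmannians in characteristic zero, classical invariant theory gives a positive answer, but it has no counterpart for the exceptional groups. We prove that the coordinate rings of the Cayley plane $E_6/P_1\subseteq \PP^{26}$ and of the Freudenthal variety $E_7/P_7\subseteq\PP^{55}$ are direct summands of polynomial rings over $\C$. The argument is uniform for minuscule flag varieties. The polynomial ring comes from a chart of the thick affine Grassmannian, and the splitting is obtained from an action of an affine Lie algebra on a local cohomology module, at and just above the critical level.
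\end{abstract}

\maketitle

\section{Introduction}

A subring $R$ of a ring $S$ is a \textit{direct summand} of $S$ if there is an $R$-linear map $S\to R$ sending $1$ to $1$. Throughout this paper we work over $\C$. Finitely generated direct summands of polynomial rings have many of the good properties of polynomial rings. They are Cohen--Macaulay \cite{HR}, they have rational singularities \cite{Bou}, they are simple modules over their rings of differential operators \cite{Smi}, and their elements have Bernstein--Sato polynomials \cite{AMHNB}.

It is much harder to decide whether a given ring is a direct summand of \emph{some} polynomial ring. Mallory showed that rational Gorenstein singularities need not be: the cone over a smooth cubic surface is not $D$-simple \cite{Mal21}. He then took up the problem for homogeneous coordinate rings in general \cite{Mal24}, finding strong obstructions to module-finite embeddings and treating del Pezzo surfaces and hypersurfaces.

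For the coordinate ring of a flag variety $G/P$, these necessary conditions are of no help in excluding a split embedding that is not module-finite. Such a ring has rational singularities, and it is $D$-simple by work of Levasseur and Stafford \cite{LS}. The standard way to get a positive answer is to write the ring as the invariants of a reductive group. The fundamental theorems for $\mathrm{SL}_n$ \cite{Weyl} do this for Grassmannians, and also for even-dimensional quadrics, using $n+1$ vectors and one covector. The first three Severi varieties $v_2(\PP^2)$, $\PP^2\times\PP^2$, and $\mathrm{Gr}(2,6)$ likewise have coordinate rings that are rings of invariants, compatibly with their symmetry groups. The fourth Severi variety is the Cayley plane, and its coordinate ring has no $E_6$-equivariant embedding in the ring of functions on a representation (Remark~\ref{rem:noequiv}). To our knowledge, the problem has been open for this variety and for the other exceptional Hermitian symmetric space, the Freudenthal variety.

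Our main result settles it for both.

\begin{theorem}[Corollary~\ref{cor:exceptional}]\label{thm:intro1}
The homogeneous coordinate rings of the Cayley plane $E_6/P_1\subseteq\PP^{26}$ and of the Freudenthal variety $E_7/P_7\subseteq \PP^{55}$ are direct summands of polynomial rings in finitely many variables.
\end{theorem}

The proof involves no case-by-case computation, and gives the following statement.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intro2}
Let $R$ be the homogeneous coordinate ring of a minuscule flag variety in its minimal embedding. Then $R$ is isomorphic to a direct summand of a polynomial ring $\C[z_0,\dots,z_N]$, in such a way that $R_1$ consists of forms of a single degree.
\end{theorem}

Suppose that the flag variety has dimension $m$, and that its group has Lie algebra $\fg$ and Coxeter number $h$. We embed $R$ in a graded ring $A$ whose $k$th piece is an integrable module of level $k$ over the affine Lie algebra $\hg$. Geometrically, $A$ is the coordinate ring of one component of Kashiwara's thick affine Grassmannian \cite{Kas}. Inverting any extremal weight vector of $A_1$ gives a polynomial ring in infinitely many variables, with one variable inverted. It therefore suffices to show that the socle generator $u$ of $H^{m+1}_\m(R)$ survives in one of these localizations of
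\[ H=H^{m+1}_{\m}(A). \]
The graded piece $H_k$ is a $\hg$-module of level $k$, and $u$ lies at the critical level $k=-h$. We prove two facts about this module.

\begin{theorem}[Theorems~\ref{thm:generation} and~\ref{thm:nontorsion}]\label{thm:intro3}
With the notation above:
\begin{enumerate}
\item An $A$-submodule of $H$ that contains $u$ and is stable under the derivations of $A$ contains $H_k$ for every $k>-h$.
\item There are an extremal weight vector $p_\nu\in A_1$ and an element of $H_0$ that is not killed by any power of $p_\nu$.
\end{enumerate}
\end{theorem}

Part (2) says that $A[1/p_\nu]$ is a solid $R$-algebra in the sense of Hochster \cite{Hoc}. In characteristic zero a solid extension need not split, by an example of Roberts \cite{Rob}; see \cite[Section~2]{HJPS}. Part (1) is what closes this gap.

Theorem~\ref{thm:intro2} extends formally to products, to other polarizations, and to GIT quotients. For all of these rings it gives Bernstein--Sato polynomials with negative rational roots and finiteness properties of local cohomology (Corollary~\ref{cor:consequences}). We do not settle the problem for arbitrary $G/P$, and our proof gives no explicit value of $N$.

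The table below lists the notation that is used in more than one section.

\medskip

\begin{tabular}{lll}
$Y$, $R$, $\m$ & minuscule variety, its ring, irrelevant ideal & Definition~\ref{def:R}\\
$m$, $h$ & dimension of $Y$, Coxeter number & Subsection~\ref{ssec:minuscule}\\
$u$ & socle generator of $H^{m+1}_\m(R)$ & Subsection~\ref{ssec:summands}\\
$\hg$, $\hn$, $\fu$ & affine Lie algebra and two subalgebras & Subsection~\ref{ssec:affine}\\
$\Cas$, $c(\lambda)$, $M^{[\gamma]}$ & Casimir operator, eigenvalues, eigenspaces & Notation~\ref{not:casimir}\\
$A$, $p$, $p_\nu$ & ring of integrable modules, extremal vectors & Definition~\ref{def:A}\\
$\cA$, $H$ & sheaf of $A$ on $Y$, top local cohomology & Notation~\ref{not:H}\\
$L_{-1},L_0,L_1$ & Sugawara operators & Lemma~\ref{lem:sugawara}\\
$\VV_k(\lambda)$ & Weyl module of level $k$ & Definition~\ref{def:weyl}\\
\end{tabular}

\section{Background}

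\subsection{Minuscule flag varieties}\label{ssec:minuscule}

Let $G$ be a simply connected simple group of type $A$, $D$, or $E$, with Lie algebra $\fg=\fn^-\oplus\fh\oplus\fn$, root system $\Delta$, Weyl group $W$, and Coxeter number $h$. Let $\rho$ be half the sum of the positive roots. We normalize the invariant form by $(\alpha,\alpha)=2$ for $\alpha\in\Delta$, and use it to identify $\fh$ with $\fh^*$. We write $V(\lambda)$ for the irreducible $G$-module of highest weight $\lambda$.

Fix a \textit{minuscule} weight $\varpi$, that is, a nonzero dominant weight with $(\varpi,\alpha)\in\{0,\pm1\}$ for all $\alpha\in\Delta$. The eigenspaces of $\operatorname{ad}\varpi$ give a grading
\[ \fg=\fg_{-1}\oplus\fg_0\oplus\fg_1, \]
in which $\fg_{-1}$ and $\fg_1$ are abelian. Let $P$ be the parabolic subgroup with Lie algebra $\fp=\fg_{-1}\oplus\fg_0$.

\begin{definition}\label{def:R}
Let $R=\bigoplus_{k\geq0}V(k\varpi)$, with the Cartan product. Set $\m=R_{>0}$, $Y=\Proj R$, and $m=\dim Y$. We call $Y$ a \textit{minuscule flag variety}.
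\end{definition}

The coefficient of the highest weight vector is a ring homomorphism $R\to\C$. It defines a point $y_0\in Y$ with stabilizer $P$. We have $Y=G/P$, $m=\dim\fg_1$, and $R_k=H^0(Y,\cO_Y(k))$.

\begin{example}
In type $A$ one obtains the Grassmannians, and in type $D$ the even-dimensional quadrics and the spinor varieties. The minuscule weights of types $B$ and $C$ give no further varieties. In type $E_6$ one obtains the \textit{Cayley plane}, with $(m,h)=(16,12)$. It is defined by the equation $x^{\#}=0$ in the $27$-dimensional exceptional Jordan algebra. In type $E_7$ one obtains the \textit{Freudenthal variety} in $\PP^{55}$, with $(m,h)=(27,18)$.
\end{example}

Since $\sum_{\alpha\in\Delta}(\lambda,\alpha)\alpha=2h\lambda$ for every $\lambda$, the roots of $\fg_1$ add up to $h\varpi$. Hence
\begin{equation}\label{eq:numerics}
\omega_Y\cong\cO_Y(-h)\qquad\text{and}\qquad m=h(\varpi,\varpi)=2(\varpi,\rho).
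\end{equation}

The following consequence of Bott's theorem is well known.

\begin{lemma}\label{lem:bott}
We have $H^j(Y,\Omega^q_Y)=0$ for $j\neq q$, and $H^j(Y,\Omega^q_Y(1))=0$ for $(j,q)\neq(0,0)$.
\end{lemma}
\begin{proof}
By \cite{Kos}, $\Omega_Y^q$ is the direct sum of the irreducible homogeneous bundles with highest weights $w\rho-\rho$. Here $w$ runs over the elements of length $q$ that are minimal in their cosets $W_\varpi w$, where $W_\varpi$ is the stabilizer of $\varpi$. Bott's theorem gives the first claim, and the second for $q=0$. If $q>0$, then $w^{-1}\varpi$ is not dominant, so it pairs to $-1$ with some simple root. Thus $w\rho+\varpi=w(\rho+w^{-1}\varpi)$ is singular, and the corresponding summand of $\Omega_Y^q(1)$ has no cohomology.
\end{proof}

\subsection{Direct summands and local cohomology}\label{ssec:summands}

We have $H^{m+1}_\m(R)_k=H^m(Y,\cO_Y(k))$. Fix a generator $u$ of the one-dimensional space $H^{m+1}_\m(R)_{-h}$. The next lemma is a form of a standard criterion, cf.\ \cite[Section~2]{HJPS}. We need it without finiteness hypotheses.

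\begin{lemma}\label{lem:criterion}
Let $S$ be a $\Z$-graded $R$-algebra. If the image of $u$ in $H^{m+1}_\m(S)$ is nonzero, then $R$ is a direct summand of $S$.
\end{lemma}
\begin{proof}
Choose a linear form $\ell$ on $H^{m+1}_\m(S)_{-h}$ with $\ell(u)=1$. By Serre duality, the pairing $(r,\eta)\mapsto\ell(r\eta)$ between $R_k$ and $H^{m+1}_\m(R)_{-h-k}$ is perfect for each $k\in\Z$. So for $s\in S_k$ there is a unique $\phi(s)\in R_k$ such that
\[ \ell(\phi(s)\eta)=\ell(s\eta)\qquad\text{for all }\eta\in H^{m+1}_\m(R)_{-h-k}. \]
By uniqueness, $\phi$ is $R$-linear and $\phi(1)=1$.
\end{proof}

\subsection{Affine Lie algebras}\label{ssec:affine}

Our reference is \cite{Kac}. Let
\[ \hg=\fg[t,t^{-1}]\oplus\C K\oplus\C d,\qquad \fu=t\fg[t],\qquad \fu^-=t^{-1}\fg[t^{-1}],\qquad \hn=\fn\oplus\fu, \]
where $K$ is central and $[d,xt^j]=jxt^j$. The eigenvalue of $K$ on a vector is its \textit{level}, and the eigenvalue of $-d$ is its \textit{energy}. Thus $xt^j$ lowers energy by $j$. All weights below are \textit{integral}, by which we mean of the form $k\Lambda_0+\mu+a\delta$ with $k,a\in\Z$ and $\mu$ a weight of $G$. The invariant form is
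\[ (k\Lambda_0+\mu+a\delta,\ k'\Lambda_0+\mu'+a'\delta)=(\mu,\mu')+ka'+k'a, \]
and we write $|\lambda|^2=(\lambda,\lambda)$. Set $\hrho=h\Lambda_0+\rho$, and let $\hW$ be the affine Weyl group. Every integral weight of positive level is $\hW$-conjugate to a unique dominant weight.

We write $\catO$ for the category $\mathcal{O}$ of \cite[Chapter~9]{Kac}. It is closed under subquotients and tensor products. The Verma module of highest weight $\lambda$ is $M(\lambda)$, and its simple quotient is $L(\lambda)$.

\begin{notation}\label{not:casimir}
Let $\Cas$ be the Casimir operator of $\hg$. It acts on any module whose energies are bounded below, and commutes with $\hg$. On the vectors of a given energy it is a finite sum of products of elements of $\hg$. On an $\hn$-invariant vector of weight $\lambda$ it acts by
\[ c(\lambda)=|\lambda+\hrho|^2-|\hrho|^2 . \]
A module $M\in\catO$ is the direct sum of the generalized eigenspaces $M^{[\gamma]}$ of $\Cas$. These are submodules, and $M\mapsto M^{[\gamma]}$ is exact. A nonzero module in $\catO$ has a nonzero $\hn$-invariant weight vector, so every eigenvalue of $\Cas$ on $M$ is attained on such a vector.
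\end{notation}

We will use the following standard results.

\begin{theorem}\label{thm:standard}
Let $\lambda$ be an integral weight, and let $e_i,f_i$ be the Chevalley generators of $\hg$, with simple roots $\alpha_i$.
\begin{enumerate}
\item \cite[Corollary~10.4]{Kac} If $\lambda$ is dominant, then $L(\lambda)$ is the quotient of $M(\lambda)$ by the submodule generated by the $\hn$-invariant vectors $f_i^{(\lambda,\alpha_i)+1}v_\lambda$.
\item \cite[Proposition~11.4]{Kac} Let $\lambda$ be dominant and let $\mu$ be a weight of $L(\lambda)$. Then $|\mu|^2\leq|\lambda|^2$, with equality only if $\mu\in\hW\lambda$. Also $c(\mu)\leq c(\lambda)$, with equality only if $\mu=\lambda$.
\item \cite[Lemma~9.6, Proposition~9.7]{Kac} Each $M\in\catO$ has a finite filtration in which every factor is either simple or has no weight $\geq\lambda$. The character of $M$ is the sum, with multiplicities, of the characters of its simple subquotients.
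\item \cite{KK} If the level of $\lambda$ is not $-h$, then $\ch L(\lambda)=\sum_\eta a_\eta\ch M(\eta)$ with $a_\lambda=1$, where the sum is over $\eta\leq\lambda$ with $\eta+\hrho\in\hW(\lambda+\hrho)$.
\end{enumerate}
\end{theorem}

\section{The ring of integrable modules}

\subsection{Definition}

Since $\varpi$ is minuscule, $\Lambda=\Lambda_0+\varpi$ is a fundamental weight of $\hg$.

\begin{definition}\label{def:A}
Let $A=\bigoplus_{k\geq0}A_k$, where $A_k=L(k\Lambda)$ has highest weight vector $p^k$. The product $A_k\otimes A_l\to A_{k+l}$ is the unique $\hg$-linear map sending $p^k\otimes p^l$ to $p^{k+l}$. For $\nu\in\hW\Lambda$, let $p_\nu$ be a generator of the one-dimensional $\nu$-weight space of $A_1$.
\end{definition}

The product exists because $A_k\otimes A_l$ is completely reducible. It is commutative and associative by uniqueness, and $\hg$ acts on $A$ by derivations. Energy is a second nonnegative grading on $A$, and each $A_k$ is finite-dimensional in each energy. The subring of energy zero is $R$. In particular $\fu R=0$, and the projection $\epsilon\colon A\to R$ is a ring homomorphism.

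\begin{notation}
Let $\fs\subseteq\fk$ be subalgebras of $\hn$ spanned by weight vectors. The graded dual $U(\fk)^\vee$ of the enveloping algebra is a commutative algebra, and it is a polynomial ring by the Poincar\'e--Birkhoff--Witt theorem. The Lie algebra $\fk$ acts on it by $(x\phi)(z)=\phi(zx)$, and the only invariants are the constants. We set
\[ \Fun(\fs\backslash\fk)=\{\phi\in U(\fk)^\vee \mid \phi(\fs\, U(\fk))=0\}. \]
We also set $\fa=t\fg_{-1}$. This is an abelian, $P$-stable subalgebra of $\fu$.
\end{notation}

The next lemma is the usual description of the big cell in a Kac--Moody flag variety. We write $A_{(p)}$ for the degree zero part of $A[1/p]$.

\begin{lemma}\label{lem:chart}
\begin{enumerate}
\item The ring $A$ is a domain, and $A_{(p)}$ embeds in $U(\hn)^\vee$, compatibly with the weights and the action of $\hn$.
\item There is an isomorphism of $R_{(p)}$-algebras $A_{(p)}\cong\Fun(\fa\backslash\fu)\otimes R_{(p)}$ that preserves energy.
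\item For each $\nu\in\hW\Lambda$, we have $A[1/p_\nu]=\C[y_1,y_2,\dots][p_\nu^{\pm1}]$ for some algebraically independent elements $y_i$ of degree zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\epsilon_0\colon A\to\C$ be the ring homomorphism that takes the coefficient of $p^k$ on $A_k$. Define
\[ \sigma\colon A\to U(\hn)^\vee,\qquad \sigma(a)(z)=\epsilon_0(za). \]
This is an $\hn$-equivariant ring homomorphism with $\sigma(p)=1$. It is injective on each $A_k$, since $A_k$ is simple. This proves (1).

Let $\alpha_i$ be the simple root with $(\Lambda,\alpha_i)=1$. Let $\fs$ be the subalgebra generated by the $e_j$ with $j\neq i$. It is the sum of the positive root spaces for the roots orthogonal to $\Lambda$. Since $(\Lambda,\alpha+n\delta)=(\varpi,\alpha)+n$, we have
\[ \fs=(\fn\cap\fg_0)\oplus\fa . \]
By Theorem~\ref{thm:standard}(1), applied to the graded dual of $A_k$, the space $\sigma(A_k)$ consists of the functionals that vanish on $\fs\,U(\hn)+e_i^{k+1}U(\hn)$. Taking the union over $k$ gives $A_{(p)}\cong\Fun(\fs\backslash\hn)$.

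Put $\fk=(\fn\cap\fg_0)\oplus\fu$, so that $\hn=\fk\oplus\fg_1$. Multiplication $U(\fk)\otimes U(\fg_1)\to U(\hn)$ is an isomorphism of coalgebras and of left $\fk$-modules. Also $\fk=\fs+\fu$ and $\fs\cap\fu=\fa$. Hence
\[ \Fun(\fs\backslash\hn)\cong\Fun(\fs\backslash\fk)\otimes U(\fg_1)^\vee\cong\Fun(\fa\backslash\fu)\otimes U(\fg_1)^\vee . \]
The part of energy zero is $R_{(p)}\cong U(\fg_1)^\vee$. This proves (2).

The remaining positive root spaces span a subalgebra $\fv$ with $\hn=\fs\oplus\fv$. Thus $A_{(p)}\cong U(\fv)^\vee$ is a polynomial ring, which proves (3) for $\nu=\Lambda$. The $e_j$ and $f_j$ are locally nilpotent derivations of $A$, so $\exp(e_j)\exp(-f_j)\exp(e_j)$ is a graded automorphism of $A$. A product of these automorphisms takes $p$ to a nonzero multiple of $p_\nu$, and (3) follows in general.
\end{proof}

\subsection{A Koszul resolution}

\begin{notation}\label{not:H}
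Let $\cA$ be the quasicoherent sheaf on $Y$ associated to the graded $R$-module $A$, and let $\cA^e$ be its summand of energy $e$. Set
\[ H=H^{m+1}_\m(A)=\bigoplus_{k\in\Z}H_k,\qquad H_k=H^m(Y,\cA(k)). \]
The part of $H$ of energy zero is $H^{m+1}_\m(R)$, so we may regard $u$ as an element of $H_{-h}$.
\end{notation}

Compute $H$ by the \v{C}ech complex on a system of parameters $x_0,\dots,x_m\in R_1$. Every derivation $\theta$ of $A$ extends to the localizations of $A$, and so acts on $H$. This action respects brackets and satisfies $\theta(av)=\theta(a)v+a\theta(v)$. In particular, $H_k$ is a $\hg$-module of level $k$. Since $x_0$ acts surjectively on $H$, we have
\begin{equation}\label{eq:divisible}
H_{k+1}=R_1H_k\qquad\text{for all }k.
\end{equation}

\begin{proposition}\label{prop:koszul}
Each $\cA^e$ is a homogeneous vector bundle of finite rank, and the fiber of $\cA$ at $y_0$ is $\Fun(\fa\backslash\fu)$. There is an exact sequence of $\cO_Y$-modules
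\[ 0\to\cA\to U(\fu)^\vee\otimes\cO_Y\to U(\fu)^\vee\otimes T_Y\to\cdots\to U(\fu)^\vee\otimes\textstyle\bigwedge^m T_Y\to0 . \]
Its maps commute with $G$ and $\fu$, and they preserve energy if $\bigwedge^qT_Y$ is given energy $q$.
\end{proposition}
\begin{proof}
The sheaf $\cA^e$ is $G$-equivariant, and by Lemma~\ref{lem:chart}(2) it is free of finite rank where $p\neq0$. So it is a homogeneous vector bundle. The formula $a\mapsto(z\mapsto\epsilon(za))$ defines a map $\cA\to U(\fu)^\vee\otimes\cO_Y$. It is $\cO_Y$-linear because $\fu R=0$, and it commutes with $G$ and $\fu$. On the fiber at $y_0$ it sends $a$ to the restriction of $\sigma(a)$ to $U(\fu)$. By the proof of Lemma~\ref{lem:chart}(2), it identifies this fiber with $\Fun(\fa\backslash\fu)$.

Since $\fa$ is abelian and $U(\fu)$ is a free left $U(\fa)$-module, the Koszul complex $\bigwedge^\bullet\fa\otimes U(\fu)$ is a resolution of $U(\fu)/\fa\,U(\fu)$. It is a $P$-equivariant complex of right $\fu$-modules. Take its graded dual and pass to the associated homogeneous bundles. As $\fa^*\cong\fg/\fp$ is the tangent space at $y_0$, this gives the sequence in the statement.
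\end{proof}

By \eqref{eq:numerics} we have $\bigwedge^qT_Y\cong\Omega_Y^{m-q}(h)$. So for each $k$ there is a spectral sequence of $\fg[t]$-modules, graded by energy,
\begin{equation}\label{eq:ss}
E_1^{q,j}=U(\fu)^\vee\otimes H^j\big(Y,\Omega_Y^{m-q}(k+h)\big)\ \Longrightarrow\ H^{q+j}(Y,\cA(k)),
\end{equation}
in which the second tensor factor has energy $q$. Comparing weights shows that $H_k\in\catO$.

\subsection{Three more derivations}

Each $A_k$ carries the Sugawara operators $L_n$ \cite[Section~12.8]{Kac}. We need only $L_{-1},L_0,L_1$. They satisfy
\[ [L_n,xt^j]=-jxt^{j+n},\qquad [L_0,L_{\pm1}]=\mp L_{\pm1},\qquad [L_1,L_{-1}]=2L_0, \]
and $L_1$ is adjoint to $L_{-1}$ for the contravariant form. The Sugawara operators are quadratic in $\hg$, so the following lemma depends on $\varpi$ being minuscule.

\begin{lemma}\label{lem:sugawara}
The operators $L_{-1},L_0,L_1$ are derivations of $A$. On $A_k$ we have $L_0=-d+\frac{km}{2h}$.
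\end{lemma}
\begin{proof}
On $A_k$ one has
\[ L_0=-d+\frac{(k\varpi,k\varpi+2\rho)}{2(k+h)} . \]
By \eqref{eq:numerics} this equals $-d+\frac{km}{2h}$, which is a derivation.

Choose root vectors with $(e_\alpha,e_{-\alpha})=1$. The definition of $L_{-1}$ gives
\[ (k+h)L_{-1}p^k=k(\varpi t^{-1})p^k+\sum_{(\alpha,\varpi)=1}(e_\alpha t^{-1})e_{-\alpha}p^k . \]
If $(\alpha,\varpi)=1$, then $\delta-\alpha$ is a positive real root orthogonal to $\Lambda$, so $(e_\alpha t^{-1})p^k=0$. The term indexed by $\alpha$ is therefore $(\alpha t^{-1})p^k$. These roots add up to $h\varpi$, so
\begin{equation}\label{eq:Lminus}
L_{-1}p^k=(\varpi t^{-1})p^k\qquad\text{for every }k.
\end{equation}

Let $\iota\colon A_{k+l}\to A_k\otimes A_l$ be the $\hg$-linear map with $\iota(p^{k+l})=p^k\otimes p^l$. For $n=\pm1$, the map
\[ \iota L_n-(L_n\otimes1+1\otimes L_n)\iota \]
commutes with every $xt^j$. It kills $p^{k+l}$: for $n=1$ because $L_1$ lowers energy, and for $n=-1$ by \eqref{eq:Lminus}. Hence it is zero. The product $A_k\otimes A_l\to A_{k+l}$ is the adjoint of $\iota$ for the contravariant forms. Taking adjoints gives the Leibniz rule for $L_{-n}$.
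\end{proof}

\section{Irreducibility of Weyl modules at level $1-h$}

\begin{definition}\label{def:weyl}
Let $\lambda$ be a dominant weight of $G$ and let $k\in\C$. The \textit{Weyl module} $\VV_k(\lambda)$ is the $\hg$-module induced from the module $V(\lambda)$ over $\fg[t]\oplus\C K\oplus\C d$ on which $\fu$ and $d$ act by zero and $K$ acts by $k$.
\end{definition}

As a module over $\fg[t^{-1}]$ we have $\VV_k(\lambda)=U(\fu^-)\otimes V(\lambda)$, independently of $k$. The action of $\fu$ and the contravariant form depend polynomially on $\kappa=k+h$. The module is simple if and only if the form is nondegenerate.

For $\lambda=0$ the next proposition is part of a theorem of Gorelik and Kac \cite{GK}. The general case is an instance of a sum formula of Jantzen and Kac--Kazhdan type, and is presumably known to experts. We give a direct proof based on the following formula of Kostant and Garland.

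\begin{theorem}[{\cite{Gar}, \cite[Section~3.4]{Kum}}]\label{thm:laplace}
Suppose that $k\Lambda_0+\lambda$ is dominant integral. Let $\partial$ be the Chevalley--Eilenberg differential on $\bigwedge^\bullet\fu^-\otimes L(k\Lambda_0+\lambda)$, and let $\partial^*$ be its adjoint for the contravariant forms on $\fu^-$ and $L(k\Lambda_0+\lambda)$. On the $V(\mu)$-isotypic part of energy $e$, the operator $\partial\partial^*+\partial^*\partial$ is the scalar
\begin{equation}\label{eq:laplace}
b(\kappa)=\kappa e-\tfrac12\big(|\mu+\rho|^2-|\lambda+\rho|^2\big).
\end{equation}
\end{theorem}

\begin{proposition}\label{prop:irreducible}
The module $\VV_{1-h}(\lambda)$ is simple for every dominant weight $\lambda$.
\end{proposition}
\begin{proof}
Suppose that the form is degenerate at $\kappa=1$. Let $e>0$ be the smallest energy in which it is degenerate, and let $V(\mu)$ occur in the radical in energy $e$. We proceed in two steps.

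\textbf{Step 1:} A determinant identity.

Let $B_q$ be the space of $\fg$-highest weight vectors of weight $\mu$ and energy $e$ in $\bigwedge^q\fu^-\otimes\VV_k(\lambda)$. Since $\VV_k(\lambda)$ is free over $U(\fu^-)$ and $e>0$, the finite complex $(B_\bullet,\partial)$ is exact. It does not depend on $\kappa$. Replacing each element of $\fu^-$ acting on $\VV_k(\lambda)$ by its transpose in $\fu$ gives an adjoint $\partial^*$ of $\partial$ that is polynomial in $\kappa$. For all large integers $k$, the map $\VV_k(\lambda)\to L(k\Lambda_0+\lambda)$ is bijective in energies at most $e$, by Theorem~\ref{thm:standard}(1). So, by Theorem~\ref{thm:laplace}, $\partial^*$ preserves $B_\bullet$ and $\partial\partial^*+\partial^*\partial=b(\kappa)$ on $B_\bullet$ for infinitely many $\kappa$, and hence for all $\kappa$.

Let $Z_q\subseteq B_q$ be the kernel of $\partial$, and put $r_q=\dim Z_{q-1}$. Let $D_q(\kappa)$ and $G_q(\kappa)$ be the Gram determinants of $B_q$ and $Z_q$ in bases independent of $\kappa$, with $G_{-1}=1$. Work over $\C(\kappa)$ and set $s=\partial^*/b$. For $v,v'\in Z_{q-1}$, the vector $sv$ is orthogonal to $Z_q$, and
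\[ \partial sv=v,\qquad \langle sv,sv'\rangle=b^{-1}\langle v,v'\rangle . \]
A basis of $Z_q$, together with the image under $s$ of a basis of $Z_{q-1}$, differs from a constant basis of $B_q$ by a unitriangular matrix. Up to nonzero constants, this gives $D_q=G_qG_{q-1}b^{-r_q}$.

For $q\geq1$, the space $B_q$ involves only energies less than $e$ in $\VV_k(\lambda)$, so $D_q(1)\neq0$. In particular no $G_q$ is identically zero. Thus, up to a nonzero constant,
\[ \prod_qD_q^{(-1)^q}=b^{\,n_0},\qquad\text{where}\quad n_0=\sum_q(-1)^{q-1}r_q=\sum_q(-1)^{q-1}q\dim B_q . \]
Since $D_0(1)=0$, we conclude that $b(1)=0$ and $n_0>0$.

\textbf{Step 2:} If $b(1)=0$, then $n_0=0$.

For any weight $\eta$ of $G$, let $\chi_\eta$ be the virtual character given by Weyl's formula. Write $x^\eta$ for the formal exponential of $\eta$, and let $z$ record energy. As $w$ runs over the monomials in the character of $\fu^-$, with multiplicity, we have
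\[ \sum_q(-1)^{q-1}q\,\ch{\textstyle\bigwedge^q}\fu^-=\prod_w(1-w)\cdot\sum_w\frac{w}{1-w}\qquad\text{and}\qquad\ch\VV_k(\lambda)=\frac{\chi_\lambda}{\prod_w(1-w)} . \]
Therefore $n_0$ is the coefficient of $\chi_\mu z^e$ in
\[ \chi_\lambda\sum_{n,j\geq1}z^{nj}\Big(\dim\fh+\sum_{\alpha\in\Delta}x^{n\alpha}\Big)=\sum_{n,j\geq1}z^{nj}\Big((\dim\fh)\chi_\lambda+\sum_{\alpha\in\Delta}\chi_{\lambda+n\alpha}\Big). \]
As $b(1)=0$ and $e>0$, we have $\mu\neq\lambda$. So the only contributions come from triples $(\alpha,n,j)$ with $nj=e$ and $\chi_{\lambda+n\alpha}=\pm\chi_\mu$. For such a triple, the equation $b(1)=0$ reads
\[ 2nj=|\lambda+\rho+n\alpha|^2-|\lambda+\rho|^2,\qquad\text{that is,}\qquad j=n+(\lambda+\rho,\alpha). \]
The reflection in $\alpha$ then sends $\lambda+\rho+n\alpha$ to $\lambda+\rho-j\alpha$, so $\chi_{\lambda-j\alpha}=-\chi_{\lambda+n\alpha}$. Hence $(\alpha,n,j)\mapsto(-\alpha,j,n)$ is a sign-reversing involution on the contributing triples, and $n_0=0$. This contradicts Step~1.
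\end{proof}

\section{Generation of local cohomology by the socle}

In this section we prove part (1) of Theorem~\ref{thm:intro3}. The edge maps of \eqref{eq:ss} at $(q,j)=(m,0)$ are $\fg[t]$-linear maps
\[ \psi_k\colon U(\fu)^\vee\otimes R_{k+h}\to H_k . \]
They raise energy by $m$. They are compatible with multiplication by $R$, because the resolution in Proposition~\ref{prop:koszul} is $\cO_Y$-linear.

\begin{lemma}\label{lem:twolevels}
\begin{enumerate}
\item Every $\fu$-invariant vector of energy $m$ in $H_{-h}$ is a multiple of $\psi_{-h}(1\otimes1)$.
\item The map $\psi_{1-h}$ is bijective, and $H_{1-h}$ is generated as a $\hg$-module by $\psi_{1-h}(1\otimes R_1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $k=-h$ in \eqref{eq:ss}. By Lemma~\ref{lem:bott}, $E_1^{q,j}=0$ unless $q+j=m$, so the spectral sequence degenerates. Thus $\psi_{-h}$ is injective, and its cokernel has a finite filtration whose factors are direct sums of copies of $U(\fu)^\vee$ with energies shifted by some $q<m$. The $\fu$-invariants of such a factor have energy $q$. So an invariant vector of energy $m$ lies in the image of $\psi_{-h}$, and (1) follows.

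Now take $k=1-h$. By Lemma~\ref{lem:bott}, the only nonzero term is $E_1^{m,0}$, so $\psi_{1-h}$ is bijective. The subspace $\psi_{1-h}(1\otimes R_1)\cong V(\varpi)$ is killed by $\fu$. Up to the shift of energy by $m$, it therefore generates a nonzero quotient of $\VV_{1-h}(\varpi)$. By Proposition~\ref{prop:irreducible}, this quotient is all of $\VV_{1-h}(\varpi)=U(\fu^-)\otimes V(\varpi)$. In each energy this space has the same finite dimension as $U(\fu)^\vee\otimes R_1$, so it fills $H_{1-h}$.
\end{proof}

\begin{theorem}\label{thm:generation}
Let $T$ be an $A$-submodule of $H$ that is stable under the derivations of $A$. If $u\in T$, then $H_k\subseteq T$ for all $k>-h$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:sugawara}, the operators $L_{-1},L_0,L_1$ act on $H$ and preserve $T$. The vector $u$ has degree $-h$ and energy zero, so $L_1u=0$ and $L_0u=-\frac m2u$. The commutation relations give
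\[ L_1L_{-1}^ju=j(j-1-m)L_{-1}^{j-1}u . \]
The coefficient is nonzero for $1\leq j\leq m$. Hence $u'=L_{-1}^mu$ is a nonzero vector of energy $m$ in $T\cap H_{-h}$.

The vector $u$ is killed by $\fu$, as it has energy zero, and by $\fg$, as it spans a one-dimensional $\fg$-module. Since $[L_{-1},\fg[t]]\subseteq\fg[t]$, the vector $u'$ is also killed by $\fg[t]$. By Lemma~\ref{lem:twolevels}(1), $u'$ is a nonzero multiple of $\psi_{-h}(1\otimes1)$. Therefore
\[ T\supseteq R_1u'=\psi_{1-h}(1\otimes R_1). \]
As $T$ is stable under $\hg$, Lemma~\ref{lem:twolevels}(2) gives $H_{1-h}\subseteq T$. The theorem now follows from \eqref{eq:divisible}.
\end{proof}

\begin{remark}
The variety $Y$ is a closed orbit in the affine Grassmannian of the adjoint group. The graded dual of $H_{-h}$ can be viewed as the space of sections of the critically twisted $D$-module of distributions along this orbit. Such modules were studied by Beilinson and Drinfeld \cite{BD} and by Frenkel and Gaitsgory \cite{FG}. We do not use their results.
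\end{remark}

\section{Nonvanishing of local cohomology on a chart}

We turn to part (2) of Theorem~\ref{thm:intro3}. We first show that $H$ is nonzero in positive degree. The argument works because $U(\fu)$ has subexponential growth.

\begin{proposition}\label{prop:nonzero}
We have $H_1\neq0$.
\end{proposition}
\begin{proof}
Let $\cV_e=(\cA^e)^*\otimes\cO_Y(-h-1)$. By Serre duality, it suffices to show that $H^0(Y,\cV_e)\neq0$ for some $e$.

By Proposition~\ref{prop:koszul}, the fiber of $\bigoplus_e(\cA^e)^*$ at $y_0$ is $U(\fu)/\fa\,U(\fu)$. Its Poincar\'e--Birkhoff--Witt filtration is $P$-stable, with associated graded module
\[ \Sym(\fu/\fa)=\Sym\big(t(\fg/\fg_{-1})\big)\otimes\Sym\big(t^2\fg[t]\big). \]
This gives a finite filtration of each $\cV_e$ by subbundles. The second tensor factor is a $G$-module, so it gives a trivial bundle. Its Hilbert series is
\[ g(z)=\prod_{j\geq2}(1-z^j)^{-\dim\fg}, \]
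which converges for $|z|<1$. The first factor gives $\Sym\cE$, where $\cE$ is the homogeneous bundle with fiber $\fg/\fg_{-1}\cong\fp^*$. Thus
\[ \sum_eh^j(Y,\gr\cV_e)z^e=F_j(z)g(z),\qquad\text{where}\quad F_j(z)=\sum_nh^j\big(Y,\Sym^n\cE\otimes\cO_Y(-h-1)\big)z^n . \]

The series $F_j$ is the Hilbert series of the $j$th cohomology of a line bundle on $X=G\times^P\fp$. The natural map $X\to\fg$ is projective and surjective, and $\dim X=\dim\fg$, so it is generically finite. These cohomology groups are therefore finitely generated graded $\C[\fg]$-modules. The zeroth has positive rank, and the others are torsion. So $F_0$ has a pole of order $\dim\fg$ at $z=1$, and $F_1$ has a pole of smaller order or none. It follows that $(F_0(z)-F_1(z))g(z)>0$ for real $z<1$ close to $1$. Some coefficient of this series is then positive, say that of $z^e$. The long exact sequences of the filtration give
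\[ h^0(Y,\cV_e)\geq h^0(Y,\gr\cV_e)-h^1(Y,\gr\cV_e)>0. \qedhere \]
\end{proof}

Since $A$ is not finitely generated, nonvanishing of $H$ in large degrees would not by itself give a nonzero localization. We use the Casimir operator to reduce to finitely many extremal vectors. The next lemma adapts the splitting argument of Beilinson and Bernstein \cite{BB}. Put $\gamma_j=c(j\Lambda)$.

\begin{lemma}\label{lem:casimir}
Let $j\geq0$. The only eigenvalue of $\Cas$ on $H_j$ is $\gamma_j$. The multiplication map $A_j\otimes H_0\to H_j$ is surjective, and all eigenvalues of $\Cas$ on its kernel are real and less than $\gamma_j$.
\end{lemma}
\begin{proof}
Multiplication gives an exact sequence of sheaves
\[ 0\to\cK\to A_j\otimes\cA\to\cA(j)\to0 \]
with compatible actions of $\hg$. Each term is a direct sum, over energies, of homogeneous vector bundles of finite rank. The elements of $\hg$ act by differential operators of order at most one. So $\Cas$ acts on each of these bundles by a differential operator.

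Consider first the sections over the open cell $Y^\circ=\{p\neq0\}$, which is a free orbit of $\exp(\fg_1)$. By Lemma~\ref{lem:chart}(1), they form modules in $\catO$. The only $\hn$-invariants of $\Gamma(Y^\circ,\cA(j))=p^jA_{(p)}$ are the multiples of $p^j$, so the only eigenvalue there is $\gamma_j$. An $\hn$-invariant element of
\[ A_j\otimes A_{(p)}\subseteq A_j\otimes U(\hn)^\vee \]
is determined by its value at $1\in U(\hn)$. Hence the weight $\mu$ of a nonzero invariant weight vector is a weight of $A_j$. The $j\Lambda$-weight space of $A_j\otimes A_{(p)}$ is spanned by $p^j\otimes1$, which is not a section of $\cK$. By Theorem~\ref{thm:standard}(2), every eigenvalue $c(\mu)$ of $\Cas$ on $\Gamma(Y^\circ,\cK)$ is less than $\gamma_j$.

Now let $\cV$ be the part of $\cK$, or of $\cA(j)$, of a fixed energy. Let $F$ be the sum of those $\fh$-weight spaces of $\Gamma(Y^\circ,\cV)$ whose weights occur in the fiber at $y_0$. It is finite-dimensional and stable under $\Cas$. Let $q$ be the characteristic polynomial of $\Cas$ on $F$. For every section $s$ over $Y^\circ$, the section $q(\Cas)s$ vanishes at $y_0$. Since $q(\Cas)$ commutes with $\fg_1$, all derivatives of $q(\Cas)s$ vanish at $y_0$ too, so $q(\Cas)s=0$. A differential operator on a vector bundle over $Y$ that kills all sections over a nonempty affine open set is zero. Hence $q(\Cas)=0$ on $\cV$, and so on $H^m(Y,\cV)$.

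The roots of $q$ are among the eigenvalues found above. The lemma follows from the exact sequence
\[ H^m(Y,\cK)\to A_j\otimes H_0\to H_j\to0. \qedhere \]
\end{proof}

The following lemma is a form of the translation principle; compare \cite{DGK}.

\begin{lemma}\label{lem:translation}
Let $\lambda$ be an integral weight of level zero. Write $\lambda+\hrho=w\xi$ with $w\in\hW$ and $\xi$ dominant. Set
\[ \Xi=\{\nu\in\hW\Lambda\mid(\nu,w\xi)=(\Lambda,\xi)\}\qquad\text{and}\qquad\beta_j=|j\Lambda+\xi|^2-|\hrho|^2 . \]
Then $\Xi$ is finite, and the following hold for every $j\geq1$.
\begin{enumerate}
\item All eigenvalues of $\Cas$ on $A_j\otimes L(\lambda)$ are real and at most $\beta_j$.
\item For some $\nu\in\Xi$, the vector $p_\nu^j\otimes v_\lambda$ has a nonzero component in $(A_j\otimes L(\lambda))^{[\beta_j]}$.
\end{enumerate}
\end{lemma}
\begin{proof}
An element $\nu\in\hW\Lambda$ has the form $\Lambda_0+\bar\nu-\frac12(|\bar\nu|^2-|\varpi|^2)\delta$, with $\bar\nu$ a weight of $G$. Since $w\xi$ has level $h$, the number $(\nu,w\xi)$ equals $-\frac h2|\bar\nu|^2$ plus an affine function of $\bar\nu$. So $\Xi$ is finite.

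Let $\mu$ be a weight of $A_j$. Then $w^{-1}\mu\leq j\Lambda$, so $(\mu,w\xi)\leq(j\Lambda,\xi)$. Together with Theorem~\ref{thm:standard}(2), this gives
\[ c(\lambda+\mu)=|\mu+w\xi|^2-|\hrho|^2\leq\beta_j, \]
with equality only if $\mu=j\nu$ for some $\nu\in\Xi$. In that case the $\mu$-weight space of $A_j$ is spanned by $p_\nu^j$.

Choose a basis $a_1,a_2,\dots$ of $A_j$ consisting of weight vectors, such that $\hn a_n$ lies in the span of $a_1,\dots,a_{n-1}$. Let $N_n$ be the submodule of $A_j\otimes L(\lambda)$ generated by the $a_i\otimes v_\lambda$ with $i\leq n$. These submodules exhaust $A_j\otimes L(\lambda)$. The quotient $N_n/N_{n-1}$ is generated by an $\hn$-invariant vector of weight $\lambda+\mu$, where $\mu$ is the weight of $a_n$. This proves (1). It also shows that $(A_j\otimes L(\lambda))^{[\beta_j]}$ is generated by the components of the vectors $p_\nu^j\otimes v_\lambda$ with $\nu\in\Xi$.

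It remains to see that this eigenspace is nonzero. By Theorem~\ref{thm:standard}(4),
\[ \ch(A_j\otimes L(\lambda))=\sum_{\eta,\mu}a_\eta\dim(A_j)_\mu\,\ch M(\eta+\mu), \]
with $\eta+\hrho\in\hW\xi$. Suppose that $\eta+\mu=\lambda+jw\Lambda$. Then $w^{-1}(\eta+\hrho)+w^{-1}\mu=\xi+j\Lambda$. Since $w^{-1}(\eta+\hrho)\leq\xi$ and $w^{-1}\mu\leq j\Lambda$, both inequalities are equalities. So $\ch M(\lambda+jw\Lambda)$ has coefficient $1$, and $c(\lambda+jw\Lambda)=\beta_j$. By Theorem~\ref{thm:standard}(3) and (4), the character of the eigenspace for an eigenvalue $\gamma$ involves only Verma modules $M(\eta)$ with $c(\eta)=\gamma$. Hence the eigenspace for $\beta_j$ is nonzero.
\end{proof}

\begin{theorem}\label{thm:nontorsion}
There are $v\in H_0$ and $\nu\in\hW\Lambda$ such that $p_\nu^jv\neq0$ for all $j\geq0$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:nonzero} and Lemma~\ref{lem:casimir}, the module $(A_1\otimes H_0)^{[\gamma_1]}\cong H_1$ is nonzero. Let $\eta$ be one of its weights. By Theorem~\ref{thm:standard}(3), $H_0$ has a finite filtration whose factors are simple or have no weight $\geq\eta-\Lambda$. If $N$ is a factor of the second kind, then $\eta$ is not a weight of $A_1\otimes N$. So there are submodules $M'\subseteq M\subseteq H_0$ with
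\[ M/M'\cong L(\lambda)\qquad\text{and}\qquad(A_1\otimes L(\lambda))^{[\gamma_1]}\neq0 . \]

Apply Lemma~\ref{lem:translation} to $\lambda$. Part (1) gives $\gamma_1\leq\beta_1$. By part (2), $\beta_1$ is an eigenvalue of $\Cas$ on $A_1\otimes H_0$, so $\beta_1\leq\gamma_1$ by Lemma~\ref{lem:casimir}. Thus $|\Lambda+\xi|^2=|\Lambda+\hrho|^2$. Lemma~\ref{lem:casimir} with $j=0$ gives $c(\lambda)=0$, that is, $|\xi|^2=|\hrho|^2$. It follows that $(\Lambda,\xi)=(\Lambda,\hrho)$, and hence $\beta_j=\gamma_j$ for all $j$.

Let $v\in M$ be a preimage of $v_\lambda$, and let $j\geq1$. By Lemma~\ref{lem:translation}(2), there is some $\nu\in\Xi$ for which $p_\nu^j\otimes v$ has a nonzero component in
\[ (A_j\otimes M)^{[\gamma_j]}\subseteq(A_j\otimes H_0)^{[\gamma_j]} . \]
By Lemma~\ref{lem:casimir}, $p_\nu^j\otimes v$ is not in the kernel of multiplication, so $p_\nu^jv\neq0$. Since $\Xi$ is finite, a single $\nu$ works for infinitely many $j$, and therefore for all $j$.
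\end{proof}

\section{The direct summand property for the Cayley plane and the Freudenthal variety}

We now combine the results of the last two sections.

\begin{theorem}\label{thm:main}
Let $R$ be the coordinate ring of a minuscule flag variety, as in Definition~\ref{def:R}. There are integers $N,e\geq1$ and an embedding of $\C$-algebras $R\subseteq S=\C[z_0,\dots,z_N]$ such that $R_1\subseteq S_e$ and $R$ is a direct summand of $S$.
\end{theorem}
\begin{proof}
Take $\nu$ as in Theorem~\ref{thm:nontorsion}. Let $T\subseteq H$ be the $A$-submodule of elements killed by a power of $p_\nu$. If $p_\nu^nv=0$ and $\theta$ is a derivation of $A$, then
\[ p_\nu^{n+1}\theta(v)=\theta(p_\nu^{n+1}v)-(n+1)\theta(p_\nu)p_\nu^nv=0 . \]
So $T$ is stable under derivations. By the choice of $\nu$, it does not contain $H_0$. By Theorem~\ref{thm:generation}, it does not contain $u$. Thus $u$ has nonzero image in
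\[ H[1/p_\nu]=H^{m+1}_\m(A[1/p_\nu]). \]
By Lemma~\ref{lem:criterion}, $R$ is a direct summand of $A[1/p_\nu]$, and hence of every ring between the two.

Write $A[1/p_\nu]=\C[y_1,y_2,\dots][p_\nu^{\pm1}]$ as in Lemma~\ref{lem:chart}(3). Since $R_1$ is finite-dimensional, there are $N,e\geq1$ such that every element of $R_1$ has the form $p_\nu f(y_1,\dots,y_N)$ with $\deg f\leq e$. As $R_1$ generates $R$, the ring $R$ is a direct summand of $S'=\C[y_1,\dots,y_N][p_\nu^{\pm1}]$.

Embed $S'$ in $S[1/z_0]$ by $p_\nu\mapsto z_0^e$ and $y_i\mapsto z_i/z_0$. Then $S[1/z_0]$ is a free $S'$-module with basis $1,z_0,\dots,z_0^{e-1}$, so $R$ is a direct summand of $S[1/z_0]$. The image of $R_1$ lies in $S_e$. Hence $R\subseteq S$, and $R$ is a direct summand of $S$.
\end{proof}

\begin{corollary}\label{cor:exceptional}
The homogeneous coordinate rings of the Cayley plane and of the Freudenthal variety are direct summands of polynomial rings in finitely many variables.
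\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $G$ of type $E_6$ and of type $E_7$.
\end{proof}

\begin{corollary}\label{cor:consequences}
Let $R'$ be a finite tensor product of coordinate rings of minuscule flag varieties, and let $B$ be the ring of invariants of a rational action of a reductive group on $R'$. For example, $B$ may be the section ring of any ample line bundle on a product of minuscule flag varieties. Then:
\begin{enumerate}
\item $B$ is a direct summand of a polynomial ring.
\item Every nonzero $f\in B$ has a Bernstein--Sato polynomial with respect to the ring $D_B$ of differential operators on $B$, and its roots are negative rational numbers.
\item For every ideal $I\subseteq B$ and every $i$, the module $H^i_I(B)$ has finite length over $D_B$ and finitely many associated primes over $B$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), tensor the retractions from Theorem~\ref{thm:main} and compose with the Reynolds operator. The section rings in the statement are the invariants of diagonalizable groups acting through the multigrading.

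By \cite{AMHNB}, statement (3) holds for every finitely generated direct summand $B$ of a polynomial ring $S$ over $\C$. By the same paper, every nonzero $f\in B$ has a Bernstein--Sato polynomial, which divides its Bernstein--Sato polynomial in $S$. The roots of the latter are negative rational numbers by \cite{Kas76}.
\end{proof}

\begin{remark}\label{rem:noequiv}
The choice of $\nu$ breaks the symmetry under $G$, and for the Cayley plane some loss of symmetry is unavoidable. Suppose that $R\subseteq\C[V]$ equivariantly, for a representation $V$ of $G$. This gives an equivariant rational map $V\dashrightarrow Y$. Choose a field $F\supseteq\C$ over which there is an exceptional Jordan division algebra $J$ \cite[Chapter~IX]{KMRT}, and twist by the corresponding torsor under $F_4\subseteq G$. The twist of $V$ is a vector space, so its $F$-points are dense. Hence the twist of $Y$ has an $F$-point. This gives a nonzero $x\in J$ with $x^\#=0$, which is impossible in a division algebra.
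\end{remark}

\begin{remark}
The minuscule hypothesis makes the resolution in Proposition~\ref{prop:koszul} have length exactly $\dim Y$, and it places $u$ at the critical level. We do not know whether the conclusion of Theorem~\ref{thm:main} holds for the other flag varieties of $E_6$ and $E_7$, or for any flag variety of $F_4$ or $E_8$.
\end{remark}

\end{document}
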